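# A Fastest Algorithm for Satisfiability and the Polynomial Hierarchy, Without Correctness Proofs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levin's universal search finds witnesses optimally but cannot tell when none exists. Hutter's algorithm applies to every well-defined problem but competes only with provably correct programs. Assuming subexponentially secure indistinguishability obfuscation and one-way functions, we describe a randomized algorithm $M$ that decides circuit satisfiability as quickly, in the worst case, as every correct program on the same number $n$ of variables, up to polynomials in the circuit size. The same holds for each level of the polynomial hierarchy, up to an overhead $2^{o(n)}$. In place of proofs, $M$ uses a polynomial-time checker for untrusted solvers. Its queries have at most $(1+\varepsilon)n$ variables, and it is sound against solvers far stronger than exhaustive search. The checker comes from a worst-case to average-case reduction that preserves the number of alternations and nearly preserves the number of variables. An oracle shows that no unconditional proof of the main result can relativize.

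## 1 Introduction & Main Result

Does a given problem have a fastest algorithm? By Blum's speed-up theorem [4], some problems do not. There are two general positive answers. Levin [19] gave an optimal algorithm for inverting any easily computed function. Hutter [14] gave, for any well-defined problem, an algorithm that keeps up with all provably correct programs.

The decision problem SAT is not fully covered by either. On an unsatisfiable input, Levin search does not know when to stop. Hutter's algorithm stops, but it ignores a fast program whose correctness is true and unprovable. We close this gap under a standard cryptographic assumption, for circuit satisfiability and for every fixed number of quantifier alternations.

A *$\Sigma_k$-formula* is a sentence
$$\Phi=\exists x_k\,\forall x_{k-1}\cdots\; C(x_k,\dots,x_1),$$
where $C$ is a Boolean circuit and $x_j$ is a block of $n_j\ge0$ variables. We write $n=\sum_jn_j$, and $m\ge n$ for the description length. The case $k=1$ is circuit satisfiability.

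A randomized program $p$ is *correct* if it outputs the truth value of every $\Sigma_k$-formula with probability at least $2/3$. Its length is $l(p)$. Its largest expected running time on formulas with at most $n$ variables and length at most $m$ is $time_p(n,m)$, where $m\ge n\ge2$.

Assumption (O), stated precisely in Section 6, is that subexponentially secure indistinguishability obfuscation and one-way functions exist.

**Theorem 1.** *Assume (O). For all $k\ge1$ and $\varepsilon>0$ there is a correct algorithm $M$ for $\Sigma_k$-formulas such that every correct program $p$ satisfies*
$$time_M(n,m)\;\le\;2^{l(p)}\cdot2^{\varepsilon n}\cdot q\cdot time_p(n,q)\qquad\text{for all }n,m,$$
*where $q=m^{O(1)}$ does not depend on $p$. For $k=1$ one may take $\varepsilon=0$. For every $k$ one may take $\varepsilon=O(1/\log n)$, with $q=(m\,n^{\log^kn})^{O(1)}$.*

Nothing about $p$ has to be provable, and its running time need not be easy to compute. Instead, $M$ tests the answers of $p$ by the following procedure.

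**Theorem 2.** *Assume (O). For all $k\ge1$ and $\varepsilon>0$ there is a randomized algorithm* Check *that, given $\Phi$ and $\lambda\ge m$, runs in time $\lambda^{O(1)}$. It sends one list of $\Sigma_k$-formulas, each with at most $(1+\varepsilon)n$ variables. It receives one bit per formula and outputs "true", "false" or "reject".*

*(i) If the bits are the truth values, it outputs the truth value of $\Phi$ with probability at least $1-2^{-n}$.*

*(ii) If the bits are computed from the list by any randomized circuit of size $2^\lambda$, it outputs the wrong truth value with probability at most $1/4$.*

*For $k=1$ one may take $\varepsilon=0$. For every $k$ one may take $\varepsilon=O(1/\log n)$, with running time $(\lambda\,n^{\log^kn})^{O(1)}$.*

The number of variables in the queries does not depend on $\lambda$. Cheating can therefore be made much more expensive than answering all queries by exhaustive search.

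Section 2 reviews earlier work, and Section 3 discusses the scope of Theorem 1. Sections 4 and 5 define $M$ and derive Theorem 1 from Theorem 2. Section 6 states the assumption and gives the oracle. Section 7 proves Theorem 2 for $k=1$, and Sections 8 and 9 prove it in general. Section 10 concludes.

## 2 Levin Search and Program Checking

Levin search runs all programs in parallel and accepts the first answer that can be verified. The verification may itself query the program, as the checkers of Blum and Kannan [5] do. This gives optimal randomized algorithms for EXP-complete and PSPACE-complete problems [1, 10]. We use the same scheme.

Whether SAT has a checker has been open since 1989 [5, 21]. It is closely related to whether unsatisfiability has an interactive proof whose prover needs only a SAT solver [3]. The prover of the sum-check protocol [20] has to count solutions, and relative to an oracle there is no checker [9].

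Micali [22] obtained computationally sound checkers for NP-complete problems by asking the solver to search for a short computationally sound proof. The number of unknowns in such a query grows with the security level. A solver able to answer all queries of that size can also forge proofs, so this does not give Theorem 1.

Obfuscation is known to turn worst-case instances into random ones. Goldwasser and Rothblum [12] showed that statistically secure obfuscation would collapse the polynomial hierarchy. Komargodski et al. [17] used obfuscation to derive one-way functions from worst-case hardness. Closest to our work, Ilango and Lombardi [15] gave fine-grained worst-case to average-case reductions for circuit satisfiability.

Our case $k=1$ is a short combination of this kind of reduction with the familiar device of hiding a real query among dummy queries [7, 8]. The main technical contribution is the reduction for arbitrary $k$, Theorem 3 below. It uses the obfuscation of samplers of Canetti, Lin, Tessaro and Vaikuntanathan [6].

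## 3 Applicability of the Fast Algorithm $M$

Let $s_k$ be the infimum of all $s$ such that some correct program for $\Sigma_k$-formulas runs in time $2^{sn}m^{O(1)}$. A priori, each improvement of $s$ might need a new program, as in Blum's theorem. Theorem 1 with $\varepsilon=O(1/\log n)$ excludes this: *the single algorithm $M$ runs in time $2^{sn}m^{O(1)}$ for every $s>s_k$.* The algorithm is explicit once the cryptographic primitives and their security parameters are given. The value of $s_k$ need not be known.

Exact optimization is also covered. Given a circuit computing an integer-valued function, $O(m)$ satisfiability tests find a maximizer. Conversely, any maximization program decides satisfiability. The bound of Theorem 1 with $\varepsilon=0$ therefore holds for this problem too.

The results have four limits.

- They are conditional on (O).
- Theorem 2 has computational soundness, so the question of Blum and Kannan for unbounded solvers remains open.
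- Theorem 1 compares worst-case times. An algorithm for tautologies that is deterministic and optimal on each tautology would give a p-optimal proof system [18].
- If exhaustive search is already optimal, Theorem 1 holds trivially. Theorem 2 does not depend on whether it is.

## 4 The Fast Algorithm $M$

Programs are prefix-free descriptions of randomized multitape Turing machines. A universal machine simulates $s$ steps of $p$ with overhead polynomial in $l(p)$ and $\log s$. Logarithms are binary.

If $m\ge2^n$ or $n$ is below a constant, $M$ uses exhaustive search, which then takes time $m^{O(1)}$. Otherwise exhaustive search takes time $2^nm^{O(1)}\le2^{cn}$ for an integer constant $c$. We then use Check with $\lambda=Km$, for a large constant $K$. Let $q_0$ bound its running time and the lengths of its queries and their restrictions.

The solver $\mathrm{Ans}_{p,s}$ answers a query with $n'$ variables as follows. It branches on the outermost $\max(n'-n,0)$ variables. It evaluates each remaining formula by the majority of $O(n+\log q_0)$ runs of $p$, each cut off after $s$ steps, and combines the results.

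**Algorithm $M(\Phi)$.** Run Exhaust and Search at equal speed, and return the first output.

**Algorithm Exhaust.** Evaluate $\Phi$ by exhaustive search.

**Algorithm Search.** For $i=1,\dots,cn$, and for each $p$ with $l(p)\le i$:

1. Put $s=2^{i-l(p)}$.
2. Run Check on $\Phi$ against $\mathrm{Ans}_{p,s}$, independently $(c+1)n$ times.
3. If all runs return the same truth value, output it.

## 5 Time Analysis

**Correctness.** Each solver used by Search is a circuit of size $(K2^n)^{O(1)}$, with an exponent independent of $K$. For large $K$ this is at most $2^\lambda$. By Theorem 2(ii), a given pair $(i,p)$ causes a wrong output with probability at most $4^{-(c+1)n}$. There are at most $cn\,2^{cn+1}$ pairs, so $M$ errs with probability less than $1/3$.

**Running time.** Let $p$ be correct, put $T=time_p(n,q_0)$, and assume $T<\infty$. Let $i^*=l(p)+\lceil\log 12T\rceil$. If $i^*>cn$, Exhaust already meets the claimed bound.

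Otherwise consider the pair $(i^*,p)$. By Markov's inequality, a truncated run of $p$ is right with probability at least $2/3-1/12=7/12$. All majority votes for this pair are therefore right, except with probability $2^{-n}$. By Theorem 2(i), Search has halted by the end of this trial, except with probability $O(n2^{-n})$. In the exceptional case Exhaust finishes the job, which adds $m^{O(1)}$ to the expected time.

By Kraft's inequality, phase $i$ costs at most $2^i\,2^{\varepsilon n}q_0^{O(1)}$. Summing over $i\le i^*$ gives expected time at most
$$2^{l(p)}\,2^{\varepsilon n}\,q_0^{O(1)}\,time_p(n,q_0).$$
Taking $q=q_0^{O(1)}$ proves Theorem 1 from Theorem 2. ∎

## 6 Assumptions

Assumption (O) provides two primitives. Both take a parameter $\kappa$ and run in time polynomial in $\kappa$ and the sizes involved. Here "indistinguishable" means that no circuit of size $2^\kappa$ has advantage more than $\nu=2^{-\kappa}$.

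- **Obfuscator** [2]. $\mathrm{Obf}(C)$ is a random circuit that always computes the same function as $C$. If $C$ and $C'$ have equal size and compute the same function, their obfuscations have equal length and are indistinguishable.
- **Puncturable pseudorandom function** [23]. This is a randomly keyed function $F$ with prescribed input and output lengths. For each input $x$ there is a punctured key that evaluates $F$ at all other inputs. Given the punctured key, $F(x)$ is indistinguishable from uniform.

Security against size $2^{\kappa^\gamma}$ with advantage $2^{-\kappa^\gamma}$, for some $\gamma>0$, gives this form after a polynomial increase of the parameter. The second primitive follows from subexponentially secure one-way functions [11, 13, 23], and is not needed for $k=1$. For constructions of the first, see [16].

Without an assumption, Theorem 1 has no relativizing proof. The argument is a standard diagonalization.

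**Proposition.** *There is an oracle $\mathcal A$ with the following property. For every oracle program $M'$ that is correct for satisfiability of circuits with $\mathcal A$-gates, there are a correct oracle program $p$ and infinitely many $n$ such that $time_{M'}(n,n^2)\ge2^n/60$, while $time_p(n,m)\le m^{O(1)}$ for $n\le m\le2^n$.*

*Proof.* Use stages $n=N_1,N_2,\dots$, with $N_1$ large and $N_{t+1}=4^{N_t}$. Assign the stages to programs in an easily computed way, infinitely many to each.

At stage $n$, go through the circuits $C$ of description length at most $2^n$ in order of length. Put $1^n0C$ into $\mathcal A$ if $C$ is satisfiable. This table is well defined, because a circuit queries only strings shorter than its description.

Let $M'$ own the stage, and let $C_n(x)$ test whether $0x\in\mathcal A$, for $|x|=n$. So far $C_n$ is unsatisfiable. Suppose $M'$ is not yet spoiled and says "unsatisfiable" on $C_n$ within $2^n/10$ steps with probability at least $1/2$. Some string $0x$ is queried during these steps with probability at most $1/10$. Add it to $\mathcal A$, leave the table unchanged, and call $M'$ spoiled. Now $M'$ errs with probability at least $2/5$. Strings added at later stages are too long to matter.

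A correct $M'$ is never spoiled. At each of its stages it therefore takes more than $2^n/10$ steps on $C_n$ with probability at least $1/6$. All tables at these stages are accurate. Let $p$ look up its input in the first of these tables that covers it. ∎

## 7 A Checker for Satisfiability

We use the isolation lemma of Valiant and Vazirani [24]. Choose $j\in\{2,\dots,n+1\}$ and an affine map $g:\mathbb F_2^n\to\mathbb F_2^j$ at random. Then any nonempty subset of $\mathbb F_2^n$ contains exactly one zero of $g$ with probability at least $1/(8n)$.

Given $C$, Check forms $N=24n+1$ *real* circuits. One is $C$ itself. The others are
$$C_i(x)=C(x\oplus a_i)\wedge[g_i(x\oplus a_i)=0],$$
with independent maps $g_i$ and uniform shifts $a_i$. It adds two kinds of *tests*: $10N$ zero circuits, and $10N$ circuits that each accept one independent uniform point.

All circuits are padded to one size, obfuscated with $\kappa$ a large multiple of $\lambda$, and sent in random order. Check rejects if a test is answered wrongly. Otherwise it outputs the OR of the answers to the real circuits. Correct answers always give the correct output.

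Suppose $C$ is unsatisfiable. At a cost of $N\nu$, replace the real circuits by zero circuits. Their positions are then a uniform $N$-subset of the $11N$ zero positions, independent of the solver's view. A wrong output requires the first zero circuit answered "satisfiable" to be real. This has probability at most $1/11$.

Suppose $C$ is satisfiable. Except with probability $e^{-3}$, some $g_i$ isolates a solution. Fix all the maps and take the first such $i$. Then $C_i$ accepts a single uniform point, so at a cost of $\nu$ we may replace it by a point test. A wrong output requires it to be the only one of $10N+1$ exchangeable point circuits that is answered "unsatisfiable". This has probability at most $1/(10N+1)$.

In both cases the error is below $1/4$. This proves Theorem 2 for $k=1$. ∎

## 8 Interpolation of Smooth Noise

With more alternations, a true subformula carries a fingerprint, such as the numbers of witnesses of its own subformulas. A solver might err on just one of a vast number of fingerprints. We will make the fingerprint a small perturbation of smooth noise. This section shows that all such perturbed laws lie extremely close to the linear span of a few of them.

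Fix $n\ge2$. Let $X\in[1,2]^d$ be a row vector with independent coordinates, each the average of $10n$ independent uniform variables on $[1,2]$. Call its density $\varphi$. Every partial derivative of $\varphi$ of order $s\le8n$ has $L_1$-norm at most $(20n)^s$. To see this, put each derivative on a different factor of the convolution.

For a $d\times d$ matrix $H$ and a vector $t$, write
$$\xi=(H,t),\qquad T_\xi x=x+xH+t.$$
The norm $\|\cdot\|$ is the largest absolute value of an entry. Put $\Lambda=180nd^2$.

**Lemma 1.** *Let $f:\mathbb R^d\to[-1,1]$ be smooth, $\|\xi\|\le1/(2d)$ and $s\le8n$. The $s$-th derivative of $\xi\mapsto\mathbb E f(T_\xi X)$ in a direction $\xi'$ has absolute value at most $(\Lambda\|\xi'\|)^s$.*

*Proof.* Let $\xi'=(H',t')$, $\tilde f=f\circ T_\xi$ and $Y(x)=(xH'+t')(\mathrm{Id}+H)^{-1}$. Multiplication by $(\mathrm{Id}+H)^{-1}$ at most doubles the norm of a vector. Hence on $[1,2]^d$ the affine functions $Y_i$ and their derivatives are bounded by $6d\|\xi'\|$.

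By the chain rule, the derivative in question equals
$$\sum_{i_1,\dots,i_s}\int(\partial_{i_1}\cdots\partial_{i_s}\tilde f)\;Y_{i_1}\cdots Y_{i_s}\,\varphi\;dx .$$
Integrate by parts $s$ times. Each derivative falls on one of the $s$ factors $Y_i$ or on $\varphi$. The sum is therefore bounded by
$$d^s\,(6d\|\xi'\|)^s\,(s+20n)^s\le(\Lambda\|\xi'\|)^s.\qquad∎$$

Fix an integer $r$ with $1\le r\le n$. For $x\in\mathbb R^e$ put $|x|=\sum_ix_i$. Let $\Delta_e=\{\alpha\in\mathbb N^e:|\alpha|\le r\}$, a set of at most $(e+1)^r$ points. The polynomials
$$L_\alpha(x)=\binom{r-|x|}{r-|\alpha|}\prod_{i=1}^e\binom{x_i}{\alpha_i}\qquad(\alpha\in\Delta_e)$$
satisfy $L_\alpha(\beta)=[\alpha=\beta]$ on $\Delta_e$. They are the Lagrange basis for polynomials of degree at most $r$, so they sum to $1$. Each is a product of $r$ affine factors. On $\|x\|\le r+1$, both its absolute value and its Lipschitz constant are at most $(3re)^r$.

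**Lemma 2.** *Let $0<(r+1)h\le1/(4d)$.*

*(a) Let $\xi$ lie in an $e$-dimensional coordinate subspace of the parameter space, with $\|\xi\|\le(r+1)h$. Identify this subspace with $\mathbb R^e$. Then*
$$\Big\|\mathrm{law}(T_\xi X)-\sum_{\alpha\in\Delta_e}L_\alpha(\xi/h)\,\mathrm{law}(T_{h\alpha}X)\Big\|_{L_1}\le\Big(1+\sum_\alpha|L_\alpha(\xi/h)|\Big)\big(\Lambda(r+1)h\big)^{r+1}.$$

*(b) Let $\|\xi\|\le1/(4d)$, and split the coordinates as $T_\xi X=(w,u)$. For $0\le n_0\le n$ and $\tau=1/(4\Lambda)$, define the set of scales*
$$\mathcal S(n_0)=\{2^{-i}(1+j\tau):\ i,j\in\mathbb Z,\ 0\le i\le n_0,\ -4n\le j\le1/\tau+4n\}.$$
*For each $\rho\in[2^{-n_0},1]$ there are coefficients $\mu_\sigma\in[-1,1]$ with sum $1$ such that*
$$\Big\|\mathrm{law}(w,\rho u)-\sum_{\sigma\in\mathcal S(n_0)}\mu_\sigma\,\mathrm{law}(w,\sigma u)\Big\|_{L_1}\le2^{-8n}.$$

*Proof.* It suffices to test against smooth $f$ with $|f|\le1$.

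(a) By Lemma 1, on $\|\xi\|\le(r+1)h$ the function $\mathbb Ef(T_\xi X)$ is within $(\Lambda(r+1)h)^{r+1}$ of its Taylor polynomial of degree $r$ at $0$. Interpolation reproduces that polynomial exactly.

(b) Choose $i$ with $2^{-i}\le\rho<2^{1-i}$. Interpolate $\sigma\mapsto\mathbb Ef(w,\sigma u)$ at $8n$ consecutive scales of spacing $2^{-i}\tau$, chosen so that $\rho$ lies in the central interval.

In the variable $\theta=\sigma/\rho$, the spacing is at most $\tau$ and all nodes lie within $4n\tau$ of $1$. We have $(w,\theta u)=T_{\xi(\theta)}X$, where $\xi(\theta)$ is affine in $\theta$ with slope of norm at most $2$. On the range of the nodes, $\|\xi(\theta)\|\le1/(2d)$. Lemma 1, applied to $(w,u)\mapsto f(w,\rho u)$, bounds the derivative of order $8n$ by $(2\Lambda)^{8n}$. The interpolation error is thus at most $(2\Lambda\tau)^{8n}=2^{-8n}$.

To bound the coefficients, put $N=4n$ and rescale the nodes to $-N+1,\dots,N$. By symmetry assume the evaluation point $x$ is in $[0,1/2]$. Every Lagrange coefficient has numerator of absolute value at most
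$$\prod_{j\ne0}|x-j|=(N-x)\prod_{j=1}^{N-1}(j^2-x^2)\le N!\,(N-1)!.$$
At node $j$, the denominator has absolute value $(N-1+j)!\,(N-j)!\ge N!\,(N-1)!$. ∎

## 9 Generalization to the Polynomial Hierarchy

The next theorem encodes every formula so that, to any bounded observer, the encoding is dominated by one distribution of tests with known answers. Constants in this section depend only on $k$ and the primitives. The *shape* of $\Phi$ is $(n_1,\dots,n_k,m)$, and $[\Phi]$ is its truth value.

**Theorem 3.** *Assume (O) and fix $k$. Let $r$ be at least a suitable constant, let $n\ge\max(2,r^{k+1}\log n)$, and let $\lambda\ge m$. There are an integer $R=n^{O(r^k)}\le2^{n/8}$ and two samplers with running time $(\lambda R)^{O(1)}$.*

*The sampler* $\mathrm{Enc}(\Phi)$ *outputs a $\Sigma_k$-formula. The sampler* $\mathrm{Test}$ *uses only the shape of $\Phi$ and outputs a $\Sigma_k$-formula with a label. These formulas have $n+O(n/r)\le2n$ variables. Moreover:*

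*(a) The label is the truth value of the test formula, except with probability $2^{-2n}$.*

*(b) For every $\Phi$ and every randomized circuit $D$ of size $2^\lambda$,*
$$\Pr[D(\mathrm{Enc}(\Phi),[\Phi])=1]\;\le\;R^2\Pr[D(\mathrm{Test})=1]+2^{-2n}.$$

**Trees and objects.** View $\Phi$ as a tree of NOR gates, with fan-in $2^{n_j}$ at height $j$. The leaves carry $C$ for odd $k$ and $\neg C$ for even $k$. Then $\Phi$ is true exactly when the root has value $0$.

An *object* of height $0$ is a bit. An object of height $j$ is a circuit with $\ell_j$ inputs whose outputs, its children, are objects of height $j-1$. Its value is the NOR of their values. Objects of equal height have equal length. Using universal circuits, an object of height $k$ converts in polynomial time into a $\Sigma_k$-formula with $\sum_j\ell_j$ variables, true exactly when the object has value $0$.

Let $S$ be a circuit that samples objects of height $j-1$. Define
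$$\mathrm{Gate}(S)=\mathrm{Obf}\big(x\mapsto S(F(x))\big),\qquad x\in\{0,1\}^{\ell_j},$$
where $F$ has a fresh key and supplies the coins of $S$. At each height, the circuits are padded to a common size that depends only on the shape and parameters. The padding also accommodates the hybrids in Lemma 3.

**Parameters.** At height $j$ there will be samplers $P_a$ ($a\in I_j$) for objects of value $1$, and $Q_b$ ($b\in J_j$) for objects of value $0$. Let $I_0$ and $J_0$ be singletons. For $j\ge1$ put $d=d_j=|I_{j-1}|+|J_{j-1}|$ and
$$I_j=\Delta_{|J_{j-1}|},\qquad J_j=\Delta_{d^2+d}\times\mathcal S(n_j),$$
using Section 8 in dimension $d$.

Since $d_{j+1}\le(nd_j)^{O(r)}$, some $R=n^{O(r^k)}$ bounds all of
$$d_{j+1},\qquad\big(3r(d_j^2+d_j)\big)^r,\qquad180nd_j^2(r+1)\qquad(1\le j\le k).$$
Put
$$h=2^{-\lceil8n/r\rceil}R^{-3},\qquad\eta=h^3,\qquad\ell_j=n_j+\lceil\log(128nR/\eta)\rceil.$$
Both $\log R$ and $\ell_j-n_j$ are $O(n/r)$. For large enough $r$ this gives $R\le2^{n/8}$ and $\sum_j\ell_j\le2n$.

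With these choices, the error in Lemma 2(a) is at most $2R^22^{-8n}$. Also $T_\xi X\in[1/2,5/2]^d$ whenever $\|\xi\|\le(r+1)h$. All scales in $\mathcal S(n_j)$ lie in $[2^{-n_j-1},3]$.

**The samplers.** Besides $P_a$ and $Q_b$, we define an encoder $E_a(z)$ for each $a\in I_j$ and each node $z$ of height $j$. At height $0$, $P$ outputs $1$, $Q$ outputs $0$, and $E(z)$ outputs the value of the leaf $z$.

For $j\ge1$, fix a default index in $J_{j-1}$ and define two ways of sampling a child.

- $S^\circ(w,u)$ runs $Q_b$ with probability $w_b/(4d)$ and $P_a$ with probability $u_a/(4d)$.
- $S(w,v,z)$ runs $Q_b$ with probability $w_b/(4d)$. With probability $\eta v_a/(4d)$ it runs $E_a(y)$ for a uniform child $y$ of $z$.

Here $a\in I_{j-1}$ and $b\in J_{j-1}$. With the remaining probability, both run the default sampler $Q$.

Each sampler at height $j$ draws fresh noise $X=(W,V)$, with $W$ indexed by $J_{j-1}$ and $V$ by $I_{j-1}$. For $a\in I_j$ and $(\alpha,\sigma)\in J_j$, the outputs are
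$$\begin{aligned}
E_a(z)&=\mathrm{Gate}\big(S(W+ha,V,z)\big),\\
P_a&=\mathrm{Gate}\big(S^\circ(W+ha,0)\big),\\
Q_{\alpha,\sigma}&=\mathrm{Gate}\big(S^\circ(w,\eta\sigma u)\big),\quad\text{where }(w,u)=T_{h\alpha}X.
\end{aligned}$$

The noise $W$ hides real children of value $0$ among dummy children. Dummy children of value $1$ would change the value of the gate. Instead, the index $a$ steers a real child of value $1$ towards $P_a$, and $V$ randomizes this steering.

**Sizes and precision.** Take $\kappa=K'\lambda$ for a large constant $K'$. At each height, a single circuit implements all the samplers, with the index and the node as inputs. Its size is polynomial in $\kappa$, $R$ and the corresponding size one level lower. Hence some $Z=(\kappa R)^{O(1)}$ bounds the cost of all samplers, of generating all hybrids below, and of converting objects to formulas. For large $K'$, every distinguisher below has size at most $2^\kappa$.

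Real numbers are implemented with $O(\kappa)$ digits. Under the natural coupling, each implemented child sampler is then within statistical distance $\nu$ of its description. Let $G(w,u)$ be the law of Gate applied to the implementation of $S^\circ(w,u)$.

We identify samplers with their laws. For a signed measure $\mu$ on objects of height $j$, put
$$\|\mu\|_{(j)}=\max_D\Big|\sum_oD(o)\mu(o)\Big|,$$
where $D$ ranges over Boolean circuits of size $2^\lambda+(k+1-j)Z$. This is a seminorm, and it is bounded by the $L_1$-norm.

**Lemma 3** (after [6]). *For child samplers $S$ and $S'$ used at height $j$,*
$$\|\mathrm{Gate}(S)-\mathrm{Gate}(S')\|_{(j)}\le2^{\ell_j}\big(\|S-S'\|_{(j-1)}+6\nu\big).$$

*Proof.* Hybrid $i$ obfuscates the circuit that uses $S'$ on inputs $x<i$ and $S$ on the others. To pass to hybrid $i+1$, puncture the key at $i$ and hardwire the output $S(F(i))$. The function is unchanged, so this costs $\nu$. Replacing $F(i)$ by uniform coins costs another $\nu$. Replacing the hardwired sample of $S$ by a sample of $S'$ costs $\|S-S'\|_{(j-1)}$. Undoing the first two steps costs $2\nu$. Finally, the extreme hybrids are each within $\nu$ of the corresponding Gate. ∎

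By Lemma 3, rounding changes each law at height $j$ by $O(2^{\ell_j}\nu)$. Our linear combinations have total absolute weight at most $R^2$. For large $K'$, all terms involving $\nu$ at one height therefore sum to at most $2^{-8n}$.

**Lemma 4.** *Define $\delta_0=0$ and $\delta_j=2^{\ell_j}\delta_{j-1}+2^{-7n}$. Let $z$ be a node of height $j$.*

*(1) If $z$ has value $1$, there is a matrix $A(z)$ with row sums $1$ and $\|A(z)-\mathrm{Id}\|\le h$ such that, for all $a\in I_j$,*
$$\Big\|E_a(z)-\sum_{a'}A_{aa'}(z)P_{a'}\Big\|_{(j)}\le\delta_j.$$

*(0) If $z$ has value $0$, there is a matrix $B(z)$ with row sums $1$ and $\|B(z)\|\le R$ such that, for all $a\in I_j$,*
$$\Big\|E_a(z)-\sum_bB_{ab}(z)Q_b\Big\|_{(j)}\le\delta_j.$$

The entries may be negative. They appear only in the analysis and are never computed.

*Proof.* Height $0$ is immediate. Let $j\ge1$, and let $\rho$ be the fraction of children of $z$ that have value $1$. Using the induction hypothesis, write
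$$2^{-n_j}\sum_{y\text{ of value }1}A(y)=\rho(\mathrm{Id}+\Gamma),\qquad 2^{-n_j}\sum_{y\text{ of value }0}B(y)=\bar B,$$
where $y$ ranges over the children of $z$. Then $\|\Gamma\|\le h$ and $\|\bar B\|\le R$. If $\rho=0$, take $\Gamma=0$.

Fix $(W,V)$. In the law of $S(W+ha,V,z)$, replace each child encoder by its linear combination. This costs at most $\delta_{j-1}$. Since the row sums are $1$, the result is exactly the law of
$$S^\circ\big(W+ha+\eta V\bar B,\ \eta\rho\,V(\mathrm{Id}+\Gamma)\big).$$
This is a genuine sampler, because the perturbations are too small to make any weight negative. Apply Lemma 3 and average over $(W,V)$. Up to $2^{\ell_j}\delta_{j-1}$ and terms involving $\nu$, the law $E_a(z)$ equals
$$\mathbb E\;G\big(W+ha+\eta V\bar B,\ \eta\rho\,V(\mathrm{Id}+\Gamma)\big).\tag{$*$}$$
Applying the kernel $G$ does not increase $L_1$-distances, so we may now use Lemma 2.

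*Case 1: $z$ has value $1$.* Then $\rho=0$. Fix $V$ and put $x=\eta V\bar B/h$, so that $\|x\|\le2h^2R^2$. The first argument in $(*)$ is $W+h(a+x)$. Apply Lemma 2(a) to the subspace of shifts of $W$, and average over $V$. This approximates $(*)$ by a combination of the $P_{a'}$ with coefficients
$$A_{aa'}(z)=\mathbb E_V\,L_{a'}(a+x).$$
The rows sum to $1$. Since $L_{a'}(a)=[a=a']$ and $L_{a'}$ is $R$-Lipschitz,
$$\|A(z)-\mathrm{Id}\|\le2h^2R^3\le h.$$

*Case 0: $z$ has value $0$.* Then $2^{-n_j}\le\rho\le1$. The argument of $G$ in $(*)$ is $(w,\eta\rho u)$, where $(w,u)=T_\xi X$ and
$$\xi=\left(\begin{pmatrix}0&0\\ \eta\bar B&\Gamma\end{pmatrix},\ (ha,0)\right),\qquad\|\xi\|\le rh.$$
Apply Lemma 2(a) in the full parameter space, which has dimension $d^2+d$. Then apply Lemma 2(b) at each node $h\alpha$. This approximates $(*)$ by a combination of the $Q_{\alpha,\sigma}$ with coefficients $L_\alpha(\xi/h)\mu_\sigma$. They sum to $1$ and have absolute value at most $R$.

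In either case, interpolation costs at most $3R^22^{-8n}$. Together with the terms involving $\nu$, this is at most $2^{-7n}$. ∎

*Proof of Theorem 3.* Let Enc run $E_0$ on the root, where $0\in I_k$ is the zero vector. Let Test run a uniformly chosen one of the at most $R$ samplers $P_a,Q_b$ of height $k$. The label is "false" for $P_a$ and "true" for $Q_b$. Both convert their object into a formula. Note that
$$\delta_k\le k\,2^{2n}\,2^{-7n}\le2^{-2n}.$$

For (b), apply Lemma 4 to the root. Every sampler in the resulting combination has label $[\Phi]$ and a coefficient of absolute value at most $R$. Test chooses each of them with probability at least $1/R$. The inequality follows.

For (a), let $e_j$ be the largest probability that some $P_a$ or $Q_b$ of height $j$ outputs an object of the wrong value. Then $e_0=0$. The value of an object depends only on its table of children, and can be computed in size $2^{2n}Z^{O(1)}$. By puncturing one input at a time, we may replace the table of $F$ by independent coins, at a cost of $2^{\ell_j}\nu$.

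All children then have their intended values, except with probability $2^{\ell_j}e_{j-1}$. A sample of $P_a$ has only $Q$-children. In a sample of $Q_b$, each child is a $P$-child with probability at least $\eta2^{-n_j}/(16R)$, for every value of the noise. By the choice of $\ell_j$, no $P$-child occurs with probability at most $e^{-8n}$, apart from rounding. Hence $e_j\le2^{\ell_j}e_{j-1}+2^{-7n}$, and $e_k\le\delta_k\le2^{-2n}$. ∎

*Proof of Theorem 2.* Take $r$ to be a large constant depending on $k$ and $\varepsilon$. For the last assertion of the theorem, take $r=\lceil\log n\rceil$. The conditions of Theorem 3 fail for only finitely many $n$, and for those Check evaluates $\Phi$ itself. Otherwise apply Theorem 3 with $\lambda$ replaced by a large constant multiple, enough to cover the circuits below.

Check draws $N=8R^2$ independent tests and inserts $\mathrm{Enc}(\Phi)$ at a uniform position. It sends the formulas and keeps the labels. It rejects if some answer differs from its label. Otherwise it outputs the answer given for $\mathrm{Enc}(\Phi)$.

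(i) Let $D(\Psi,\beta)$ test by exhaustive search whether $[\Psi]\ne\beta$. By (a) and (b), $\mathrm{Enc}(\Phi)$ has truth value $[\Phi]$, except with probability $(R^2+1)2^{-2n}$. All labels are right, except with probability $N2^{-2n}$. The sum is at most $2^{-n}$.

(ii) Fix the solver. Let $D_i(\Psi,\beta)$ put $\Psi$ with label $\beta$ at position $i$, fill the other positions with fresh tests, and run the solver. It outputs $1$ if position $i$ is the only one where answer and label differ. The probability of a wrong output is
$$\frac1{N+1}\sum_i\Pr[D_i(\mathrm{Enc}(\Phi),[\Phi])=1]\;\le\;\frac{R^2}{N+1}\sum_i\Pr[D_i(\mathrm{Test})=1]+2^{-2n}.$$
The probabilities on the right belong to disjoint events in a single experiment with $N+1$ independent tests. They sum to at most $1$. The error is therefore at most $1/8+2^{-2n}\le1/4$. ∎

## 10 Summary & Outlook

Under subexponentially secure obfuscation and one-way functions, circuit satisfiability and each level of the polynomial hierarchy have a worst-case fastest algorithm among all correct programs, up to the overheads in Theorem 1. Correctness proofs are replaced by tests among which a solver cannot reliably locate the real query. The tests use almost the same number of variables as the input, which is what makes them usable in universal search.

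Three questions remain. Can obfuscation be replaced by a weaker assumption, such as learning with errors? Can the factor $2^{\varepsilon n}$ be removed for $k\ge2$? Does the result hold for CNF formulas, where encoding an obfuscated circuit in the usual way would introduce too many variables?
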